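\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\cv}{\overline{cv(F_n)}}
\newcommand{\CV}{\overline{\mathrm{CV}(F_n)}}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\FZ}{\mathcal{FZ}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Hyperfiniteness in Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the orbit equivalence relation of $\Out(F_n)$ on the Gromov boundary of the free factor graph is hyperfinite. We deduce this from hyperfiniteness of the action on the whole compactification of Outer space. The proof associates to a tree with dense orbits a sequence of graphs which record first returns of the leaves of its dual lamination, and which plays the role of a continued fraction expansion.
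\end{abstract}

\maketitle

\section{Introduction}

An equivalence relation on a standard Borel space is called \emph{hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes. We call a Borel action of a countable group hyperfinite if its orbit equivalence relation is.

The basic example is the action of $\mathrm{GL}_2(\Z)=\Out(F_2)$ on the irrational numbers, which form the Gromov boundary of the Farey graph. By Serret's theorem, two irrational numbers lie in the same orbit if and only if their continued fraction expansions have a common tail. Relations of this kind are hyperfinite \cite{DJK94}.

Many boundary actions are now known to behave in the same way. This includes the action of a hyperbolic group on its boundary \cite{HSS20,MS20,NV25} and of a relatively hyperbolic group on its Bowditch boundary \cite{Ka22}. For mapping class groups, Przytycki and Sabok proved the following.

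\begin{theorem}[\cite{PS21}]\label{ps}
The action of the mapping class group of an oriented surface of finite type on the Gromov boundary of its curve graph is hyperfinite.
\end{theorem}

For the outer automorphism group $\Out(F_n)$ of a free group of rank $n\geq 3$, the counterpart of the curve graph is the \emph{free factor graph} $\FF$. It is hyperbolic \cite{BF14}, and so is the \emph{cyclic splitting graph} $\FZ$ \cite{Ma14}. Our first goal is the analog of Theorem \ref{ps}.

\begin{theorem}\label{boundary}
For $n\geq 3$, the actions of $\Out(F_n)$ on $\partial\FF$ and on $\partial\FZ$ are hyperfinite.
\end{theorem}

These relations are not smooth. Hence they are Borel bireducible with eventual equality of binary sequences \cite{DJK94}, and Theorem \ref{boundary} determines their complexity exactly.

The points of these boundaries are classes of special $\mathbb R$-trees. Our second goal is to treat all trees at once. Let $\cv$ be the space of minimal very small actions of $F_n$ on $\mathbb R$-trees. Its projectivization $\CV$ is the usual compactification of Outer space.

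\begin{theorem}\label{outer}
For $n\geq 2$, the actions of $\Out(F_n)$ on $\cv$ and on $\CV$ are hyperfinite.
\end{theorem}

Thus the orbit relation is hyperfinite even at trees whose stabilizers are far from amenable. The main step is a version of Serret's theorem. Denote by $\D\subset\cv$ the set of trees with dense orbits, and by $[T]$ the projective class of $T$.

\begin{theorem}\label{serret}
There are a standard Borel space $\Omega$ and Borel maps $I_k:\D\to\Omega$ and $\delta_k:\D\to(0,\infty)$, $k\geq 1$, with the following properties.
\begin{enumerate}
\item $[T]$ and $[T']$ lie in the same $\Out(F_n)$-orbit if and only if there are $k,l$ with $I_{k+j}(T)=I_{l+j}(T')$ for all $j\geq 0$.
\item $T$ and $T'$ lie in the same orbit if and only if $k,l$ can be chosen so that in addition $\delta_{k+j}(T)=\delta_{l+j}(T')$ for all $j\geq 0$.
\end{enumerate}
\end{theorem}

The closest earlier result for $\Out(F_n)$ is due to Bestvina, Guirardel and Horbez \cite{BGH22}, who showed that the action on arational trees is Borel amenable. By \cite{CFW81}, this gives hyperfiniteness outside a null set for any given quasi-invariant measure, but it does not give hyperfiniteness everywhere. Oyakawa \cite{Oy24} showed that every countable acylindrically hyperbolic group has \emph{some} non-elementary acylindrical action whose boundary action is hyperfinite. His space is constructed for the purpose, and the result does not apply to $\FF$. To our knowledge, Theorems \ref{boundary} and \ref{outer} were open for every $n\geq 3$. We do not treat the boundary of the free splitting graph or the space of currents.

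Our use of compactness has a parallel in the approach of Hamenst\"adt and Hensel \cite{HH18} to stability. They study a point of $\partial\FF$ through the laminations dual to it. They obtain uniform constants by compactness: a sequence which violates a bound has a limit which contradicts duality. This yields lines of minima which are canonical up to bounded error. We apply similar limit arguments to individual leaves. Bounded errors are of no use for hyperfiniteness, however, and the point is to obtain objects which eventually do not depend on any choice at all.

The result resembles Agol's maximal splitting sequences for measured laminations \cite{Ag11} and Durand's derived sequences of return words \cite{Du98}. A different induction for trees, which depends on a free basis, is studied in \cite{CH14,CHR15}. The use of finitely many singular leaves as canonical base points is familiar from symbolic dynamics \cite{DDMP16}. Here their finiteness is a theorem of Coulbois and Hilion \cite{CH14}.

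\medskip
\noindent{\bf Organization:}
Section \ref{tools} lists the results we quote. In Section \ref{connected} we show that a dual lamination cannot be split into pieces. Section \ref{returns} constructs the return graphs of a tree. In Section \ref{frames} we show that trees equipped with such a graph can be classified by real invariants. Section \ref{proofs} contains the proofs of the theorems, and Section \ref{examples} gives examples.

\section{Borel and geometric tools}\label{tools}

\subsection{Equivalence relations}

A Borel equivalence relation is \emph{smooth} if it has a Borel complete invariant with values in a standard Borel space. Two sequences $(a_k),(b_k)$ are \emph{tail equivalent} if there are $k,l$ with $a_{k+j}=b_{l+j}$ for all $j\geq 0$. The following is contained in Sections 5 and 8 of \cite{DJK94} and Proposition 1.3 of \cite{JKL02}.

\begin{proposition}\label{borel}
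A Borel equivalence relation $E$ on $X$ with countable classes is hyperfinite in each of the following cases.
\begin{enumerate}
\item $E$ is smooth, or $E$ is the preimage of tail equivalence under a Borel map $X\to\Omega^{\mathbb N}$, where $\Omega$ is standard Borel.
\item There is an injective Borel map which sends $E$-equivalent points to points equivalent under a hyperfinite relation, or under a product of two such relations.
\item $E$ contains a hyperfinite relation $E'$, and every $E$-class consists of finitely many $E'$-classes.
\end{enumerate}
\end{proposition}

We use three standard facts \cite[15.1, 18.10, 18.18]{Ke95}. An injective Borel map has Borel image and Borel inverse. A Borel set with countable sections is a countable union of graphs of Borel maps. A Borel set with $\sigma$-compact sections has Borel projection.

\subsection{Trees and their dual laminations}

We identify a tree in $\cv$ with its translation length function. The set $\D$ is Borel. For $T\in\D$, let $\overline T$ be the metric completion and $\widehat T=\overline T\cup\partial T$. The \emph{observers' topology} on $\widehat T$ is generated by the components of complements of points. It makes $\widehat T$ a dendrite \cite{CHL07}. In particular $\widehat T$ is compact, metrizable and contractible.

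\begin{theo}[\cite{LL03,CHL07,CHL08}]\label{qmap}
Let $T\in\D$.
\begin{enumerate}
\item Stabilizers of nondegenerate arcs in $\overline T$ are trivial.
\item Every orbit map $F_n\to T$ extends continuously to one and the same equivariant surjection $Q:\partial F_n\to\widehat T$. Each point of $\partial T$ has a single preimage.
\item On the \emph{dual lamination}
\[L(T)=\{(\xi,\eta)\mid \xi\neq\eta,\ Q(\xi)=Q(\eta)\},\]
the map $\ell=(\xi,\eta)\mapsto Q(\ell)=Q(\xi)\in\overline T$ is continuous for the metric topology on $\overline T$.
\end{enumerate}
\end{theo}

The elements of $L(T)$ are called \emph{leaves}. There are leaves since $\partial F_n$ is totally disconnected and $\widehat T$ is connected. Fix a free basis of $F_n$ with Cayley tree $Y$. We view leaves as lines in $Y$. The leaves through a given vertex form a compact set.

Call $x\in\overline T$ \emph{special} if $\Stab(x)$ is nontrivial or if $Q^{-1}(x)$ has at least three points. Note that $\partial\Stab(x)\subset Q^{-1}(x)$. The index bounds of Gaboriau and Levitt \cite{GaL95} and of Coulbois and Hilion \cite[Theorem 5.3]{CH14} give the following.

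\begin{theo}[\cite{GaL95,CH14}]\label{index}
A tree $T\in\D$ has finitely many orbits of special points. For each special point $x$, the group $\Stab(x)$ is finitely generated and has finitely many orbits in $Q^{-1}(x)-\partial\Stab(x)$.
\end{theo}

We also use the following fact from the appendix of \cite{GuL17}. If the length function of $T\in\cv$ is the sum of those of $T_1,T_2\in\cv$, then there are equivariant alignment preserving maps $T\to T_i$, and the metric of $T$ is the sum of the two pulled back pseudometrics. We then write $T=T_1+T_2$.

\subsection{The two Gromov boundaries}

A tree is \emph{mixing} if every segment is covered by finitely many translates of any nondegenerate segment. The boundary $\partial\FF$ is a quotient of the set of arational trees \cite{BR15,H12}. These are mixing \cite{Re12}, and two of them are identified if they have the same observers' topology \cite{CHL07}. The boundary $\partial\FZ$ is a quotient of the set of $\mathcal Z$-averse trees, and the mixing representatives of a boundary point are described in Section 5 of \cite{Ho16}. Both sets of trees are defined by countably many open conditions in $\partial\mathrm{CV}(F_n)$. We need only the following summary.

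\begin{theo}[\cite{BR15,H12,Re12,CHL07,Ho16}]\label{gromov}
Let $X=\FF$ or $X=\FZ$. There are an invariant Borel set $\mathcal A$ of projective trees with dense orbits and a continuous equivariant surjection $\pi:\mathcal A\to\partial X$. Each fibre of $\pi$ contains a mixing tree $[T]$. The mixing trees in this fibre are exactly those which admit an equivariant alignment preserving bijection onto $T$.
\end{theo}

A \emph{length measure} on $T$ is a compatible family of finite Borel measures on the segments of $T$.

\begin{theo}[{\cite[Section 5]{Gu00}}]\label{measures}
For $T\in\D$, the cone of invariant non-atomic length measures on $T$ has finitely many extreme rays and is spanned by them.
\end{theo}

\section{Dual laminations cannot be split}\label{connected}

In this section we prove a connectedness property of $L(T)$. It will show that the graphs of Section \ref{returns} are connected. The argument is an elementary form of the fact that the $F_n$-module $H^1(F_n;\Z F_n)$ has only scalar endomorphisms.

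Fix $T\in\D$. Let $R\subset\partial F_n\times\partial F_n$ be the union of $L(T)$ and the diagonal. It is a compact equivalence relation with quotient $\widehat T$.

\begin{lemma}\label{primitive}
Let $c:R\to\Z$ be continuous, with $c(\xi,\eta)+c(\eta,\zeta)=c(\xi,\zeta)$ whenever $\xi,\eta,\zeta$ are equivalent. Then there is a locally constant function $f:\partial F_n\to\Z$ with $c(\xi,\eta)=f(\xi)-f(\eta)$ on $R$. It is unique up to an additive constant.
\end{lemma}

\begin{proof}
Let $x\in\widehat T$ and $\xi_0\in Q^{-1}(x)$. The function $c(\cdot,\xi_0)$ on the closed set $Q^{-1}(x)$ extends to a locally constant function $f_x$ on the Cantor set $\partial F_n$. The pairs $(\xi,\eta)\in R$ with $c(\xi,\eta)\neq f_x(\xi)-f_x(\eta)$ form a compact set whose image in $\widehat T$ misses $x$. Hence $f_x$ solves the problem over an open neighborhood $U_x$ of $x$.

Since $Q$ is a closed map, the difference $f_x-f_y$ descends to a locally constant function on $U_x\cap U_y$. These functions form a \v Cech cocycle. It is a coboundary because $\widehat T$ is contractible. After correction by locally constant functions on the $U_x$, the $f_x$ therefore patch to a global solution. Two solutions differ by a locally constant function on the connected space $\widehat T$.
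\end{proof}

\begin{proposition}\label{nosplit}
Let $L(T)$ be partitioned into nonempty open sets $L_i$ which are permuted by $F_n$. Suppose that any two leaves with a common endpoint lie in the same set. Then there is only one set.
\end{proposition}

\begin{proof}
For an oriented edge $e$ of $Y$, let $\chi_e$ be the characteristic function of the set of ends to which $e$ points. Define $c_{e,i}:R\to\Z$ to be $\chi_e(\xi)-\chi_e(\eta)$ on $L_i$ and zero elsewhere. This function vanishes near the diagonal, and $L_i$ is open and closed in $L(T)$, so it is continuous. All leaves in one fibre of $Q$ lie in the same set of the partition, so it satisfies the cocycle identity. Let $f_{e,i}$ be given by Lemma \ref{primitive}.

By compactness, only finitely many $L_i$ contain a leaf through $e$. For all other $i$ the function $f_{e,i}$ is constant. Thus only finitely many orbits of pairs $(e,i)$ give non-constant functions. By uniqueness, the family $f_{e,i}$ is equivariant up to constants. Hence there is $r>0$ such that $f_{e,i}(\xi)=f_{e,i}(\eta)$ whenever the line $(\xi,\eta)$ has distance more than $r$ from $e$.

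Fix $i$. For any two distinct points $\xi,\eta\in\partial F_n$ put
\[z_{\xi\eta}(e)=f_{e,i}(\xi)-f_{e,i}(\eta).\]
We have $\chi_e+\chi_{\bar e}=1$, and the sum of $\chi_e$ over the edges issuing from a vertex equals $1$. By uniqueness in Lemma \ref{primitive}, $z_{\xi\eta}$ is antisymmetric and has zero divergence at every vertex. It is supported in the $r$-neighborhood of the line $(\xi,\eta)$. Its value on an edge pointing away from this line is the sum of its values on the edges at any given greater depth behind that edge, and hence is zero. So $z_{\xi\eta}$ is a constant flow along the line:
\[z_{\xi\eta}(e)=\lambda(\xi,\eta)\bigl(\chi_e(\xi)-\chi_e(\eta)\bigr).\]

For distinct $\xi,\eta,\zeta$, evaluate the identity $z_{\xi\eta}+z_{\eta\zeta}=z_{\xi\zeta}$ on the three legs of their tripod. This gives $\lambda(\xi,\eta)=\lambda(\eta,\zeta)=\lambda(\xi,\zeta)$. Hence $\lambda$ is constant. But by construction $\lambda=1$ on $L_i$ and $\lambda=0$ on $L(T)-L_i$.
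\end{proof}

\section{Return graphs}\label{returns}

We now associate to $T\in\D$ and to each small $\epsilon>0$ a connected graph $\G_\epsilon(T)$ whose vertices are the special points. The definition uses the Cayley tree $Y$, but we shall see that its germ at $\epsilon=0$ does not.

\subsection{Cores and visits}

The \emph{core} $C_x\subset Y$ of a special point $x$ is the smallest subtree which contains the axes of all nontrivial elements of $\Stab(x)$ and the centers of all tripods with ends in $Q^{-1}(x)$. It is nonempty, and $C_{gx}=gC_x$.

\begin{lemma}\label{cores}
\begin{enumerate}
\item Every leaf $\ell$ with $Q(\ell)=x$ meets $C_x$.
\item $\Stab(x)$ acts cocompactly on $C_x$.
\item Every vertex of $Y$ lies in finitely many cores. For each $r$, there are only finitely many orbits of pairs of special points $x,y$ with $d_Y(C_x,C_y)\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
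If $Q^{-1}(x)$ has at least three points, then $\ell$ contains the center of a tripod. Otherwise $P=\Stab(x)$ is cyclic and $\ell$ is its axis. This shows (1).

If $P$ is trivial, then $C_x$ is finite by Theorem \ref{index}. Otherwise $P$ acts freely and cocompactly on its minimal subtree $Y_P\subset Y$. By Theorem \ref{index}, each vertex of $Y_P$ is the projection of finitely many points of $Q^{-1}(x)-\partial P$. A center outside $Y_P$ is the vertex at which the rays to two points with the same projection part. So there are finitely many $P$-orbits of such centers, and (2) follows.

By (2) and Theorem \ref{index}, there are finitely many orbits of pairs $(x,v)$ with $v$ a vertex of $C_x$. As $F_n$ acts freely and transitively on the vertices of $Y$, this gives (3).
\end{proof}

\begin{definition}
A leaf $\ell$ \emph{$\epsilon$-visits} the special point $x$ if $\ell$ meets $C_x$ and $d_T(Q(\ell),x)<\epsilon$.
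\end{definition}

By Theorem \ref{qmap}, this is an open condition on $\ell$. Two points which are $\epsilon$-visited by the same leaf have distance less than $2\epsilon$ in $\overline T$. Thus Lemma \ref{cores}(3) implies:
\begin{equation}\label{far}
\parbox{0.84\textwidth}{for every $r$ there is $\epsilon>0$ such that distinct special points at distance less than $2\epsilon$ have cores at distance more than $r$.}
\end{equation}
Let $\epsilon_0=\epsilon_0(T)$ be the largest number of the form $1/m$ for which \eqref{far} holds with $r=0$. For $\epsilon\leq\epsilon_0$, the cores of the points $\epsilon$-visited by a leaf $\ell$ meet $\ell$ in a locally finite family of disjoint intervals. So these points are ordered along $\ell$ like an interval of integers.

\begin{definition}
For $\epsilon\leq\epsilon_0$, the \emph{return graph} $\G_\epsilon(T)$ has the special points as vertices. Two of them are joined by an edge if they are consecutive among the points $\epsilon$-visited by some leaf.
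\end{definition}

\begin{lemma}\label{gaps}
For every $\epsilon>0$ there is $r$ such that every segment of length $r$ of every leaf $\ell$ meets the core of a point $\epsilon$-visited by $\ell$.
\end{lemma}

\begin{proof}
Otherwise, after translating, we find leaves $\ell_k$ whose subsegment of length $2k$ centered at $1$ meets no such core. A subsequence converges to a leaf $\ell$. If $\ell$ visited a point $x$, then for large $k$ so would $\ell_k$, and its central segment would meet $C_x$. Thus the set $\Lambda$ of leaves which $\epsilon$-visit no point is nonempty. It is closed and invariant, so it defines a subshift of reduced words.

If this subshift has a periodic point, then $\Lambda$ contains the axis $\ell$ of some $g\neq 1$, and $g$ fixes $Q(\ell)$. If not, the subshift is infinite and therefore contains two distinct sequences which agree on a half-line. Then $\Lambda$ contains two distinct leaves with a common ray, and their fibre has at least three points. In both cases $\Lambda$ contains a leaf $\ell$ for which $Q(\ell)$ is special. By Lemma \ref{cores}(1), $\ell$ visits $Q(\ell)$. This is a contradiction.
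\end{proof}

\begin{proposition}\label{graph}
For $\epsilon\leq\epsilon_0$, the graph $\G_\epsilon(T)$ is connected and has an edge. The union of the graphs $\G_{\epsilon'}(T)$ with $\epsilon\leq\epsilon'\leq\epsilon_0$ has finitely many orbits of edges.
\end{proposition}

\begin{proof}
The constant $r$ of Lemma \ref{gaps} for $\epsilon$ works for all $\epsilon'\geq\epsilon$. So the cores of the endpoints of an edge of $\G_{\epsilon'}(T)$ have distance at most $r+2$, and Lemma \ref{cores}(3) gives the second statement.

Every leaf $\epsilon$-visits some point, and all points it visits lie in one component of $\G_\epsilon(T)$. This partitions $L(T)$ into open sets indexed by the components and permuted by $F_n$. None of them is empty, because each special point is visited by the leaves in its fibre.

Two leaves with a common endpoint share a ray and have the same image under $Q$. By Lemma \ref{gaps} they visit a common point. Proposition \ref{nosplit} now shows that there is only one component. Since $F_n$ fixes no point of $\overline T$, there is more than one vertex.
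\end{proof}

\subsection{Independence of the basis}

\begin{proposition}\label{germ}
For fixed $T$, the return graphs defined by two free bases of $F_n$ coincide for all sufficiently small $\epsilon$.
\end{proposition}

\begin{proof}
Let $Y'$ be the Cayley tree of the second basis, with cores $C'_x$. Both trees have vertex set $F_n$, and the two metrics are bilipschitz equivalent. Choose $r$ so that, in both metrics, geodesics of $Y$ and $Y'$ with the same finite or infinite endpoints have Hausdorff distance at most $r$. By Lemma \ref{cores}(2) and Theorem \ref{index}, we may assume that the same holds for $C_x$ and $C'_x$, for every $x$.

\emph{The visits agree.} We claim that for small $\epsilon$, a leaf $\ell$ with $d_Y(\ell,C_x)\leq 2r$ and $d_T(Q(\ell),x)<\epsilon$ meets $C_x$. Suppose not. By cocompactness, there are a special point $x$, a vertex $v$, and leaves $\ell_k$ through $v$ which miss $C_x$ and satisfy $Q(\ell_k)\to x$. A line through $v$ meets $C_x$ exactly when it contains the projection of $v$ to $C_x$. Hence a limit $\ell$ of the $\ell_k$ misses $C_x$. But $Q(\ell)=x$, which contradicts Lemma \ref{cores}(1).

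The claim shows that for small $\epsilon$, every $\epsilon$-visit for $Y'$ is an $\epsilon$-visit for $Y$. The converse follows by symmetry.

\emph{Their order agrees.} Let $\ell$ visit the distinct points $x,y,z$, and suppose that $y$ is the middle one in $Y$. Then the shortest segment $\beta\subset Y$ from $C_x$ to $C_z$ meets $C_y$. Let $\beta'\subset Y'$ be the shortest segment from $C'_x$ to $C'_z$. Its endpoints are $r$-close to $C_x$ and $C_z$, so the geodesic of $Y$ joining them comes within $r$ of every point of $\beta$. It follows that $d_Y(\beta',C'_y)\leq 3r$.

If $y$ were not the middle one in $Y'$, then $\beta'$ would be a subsegment of $\ell$ separated from $C'_y$ by $C'_x$ or by $C'_z$. This would give
\[d_{Y'}(\beta',C'_y)\geq\min\{d_{Y'}(C'_x,C'_y),\,d_{Y'}(C'_z,C'_y)\}.\]
By \eqref{far}, the right side tends to infinity as $\epsilon\to 0$, uniformly in $\ell,x,y,z$. So for small $\epsilon$ the two betweenness relations agree on every leaf, and then so do the edges.
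\end{proof}

The graphs also single out a discrete set of scales. Let $D(T)$ be the set of all numbers $d_T(x,y)$, where $x,y$ span an edge of $\G_\epsilon(T)$ for some $\epsilon\leq\epsilon_0$.

\begin{corollary}\label{scales}
The elements of $D(T)\cap(0,\epsilon_0]$ form a sequence $\delta_1(T)>\delta_2(T)>\cdots$ which tends to zero. Changing the basis, or replacing $\epsilon_0$ by a smaller number, changes $D(T)$ by a finite set.
\end{corollary}

\begin{proof}
Edges of $\G_\epsilon(T)$ exist and have length in $(0,2\epsilon)$, so $D(T)$ accumulates at zero. An edge of length at least $2\epsilon$ can only occur in graphs $\G_{\epsilon'}(T)$ with $\epsilon'>\epsilon$. By Proposition \ref{graph}, there are finitely many such lengths. The last statement follows from Propositions \ref{graph} and \ref{germ}.
\end{proof}

\subsection{Measurability}

\begin{lemma}\label{measurable}
The special points of $T\in\D$ can be enumerated so that their distances, the action of $F_n$ on them, the numbers $\epsilon_0(T)$ and $\delta_k(T)$, and the edges of $\G_\epsilon(T)$ depend in a Borel way on $T$ and $\epsilon$.
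\end{lemma}

\begin{proof}
Take the first pair of hyperbolic elements with disjoint axes in an enumeration of $F_n\times F_n$. Let $p_T$ be the point of the first axis nearest to the second. The distances $d_T(gp_T,hp_T)$ are Borel in $T$ \cite{Pa89}.

If $\xi_k$ is the prefix of length $k$ of $\xi\in\partial F_n$, then $\xi_kp_T\to Q(\xi)$ in the observers' topology. In terms of Gromov products, this implies
\[d_T(gp_T,Q(\xi))=\lim_{m\to\infty}\ \inf_{k,l\geq m}(\xi_kp_T\mid\xi_lp_T)_{gp_T}.\]
The orbit of $p_T$ is dense in $\overline T$. So the condition $Q(\xi)\in\overline T$ is Borel in $(T,\xi)$, and $d_T(Q(\xi),Q(\eta))$ is a Borel function where it is defined.

The set of all $(T,\xi,\eta,\zeta)$ with $\xi,\eta,\zeta$ distinct points of one fibre is Borel, and its sections over $(T,\xi)$ are $\sigma$-compact. Hence it is a Borel condition that $Q(\xi)$ is special. A special point with nontrivial stabilizer is the image of an endpoint of an elliptic element. The other special points have only countably many preimages altogether. This yields a Borel enumeration.

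It remains to note that the following sets of witnesses are $\sigma$-compact for fixed $T$: the triples in a fibre with a given center; the leaves on which $x,y$ are consecutive $\epsilon$-visits; and the pairs $(\epsilon,\ell)$ with this property. For the last two sets, visiting $x$ and $y$ is an open condition. Not visiting any of the finitely many other points whose core meets the segment between $C_x$ and $C_y$ is a closed condition. So cores, edges and $D(T)$ are Borel.
\end{proof}

\section{Trees with a frame}\label{frames}

A \emph{frame} for $T\in\D$ is a connected simplicial $F_n$-graph with finite quotient whose vertex set is an invariant subset of $\overline T$. Return graphs are frames. The aim of this section is a smooth classification of framed trees. If $F_n$ acts freely on $T$, this is easy, since a frame then has only finitely many symmetries modulo $F_n$. In general it may have a large group of symmetries.

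By Theorem \ref{qmap}(1), $F_n$ acts freely on the oriented edges of a frame. Its vertex stabilizers are finitely generated. So only countably many abstract $F_n$-graphs occur as frames. Fix one of them, say $\G$.

Let $\mathcal M$ be the set of metrics on the vertex set of $\G$ which are induced by equivariant embeddings into $\overline T$ for some $T\in\D$. Such a metric $d$ determines $T$, since the translation length of $g$ equals
\begin{equation}\label{length}
\max\{0,\ d(x,g^2x)-d(x,gx)\}
\end{equation}
for any vertex $x$. Let $\Delta$ be the countable group of pairs $(\Phi,\varphi)$, where $\Phi\in\Aut(F_n)$ and $\varphi$ is a $\Phi$-equivariant automorphism of $\G$. It acts on $\mathcal M$ and on the set of $F_n$-orbits of oriented edge paths. Let $\Delta^0$ be the subgroup which fixes every orbit of oriented edges.

\begin{lemma}\label{noether}
Every set $W$ of orbits of edge paths has a finite subset $W_0$ such that an element of $\Delta^0$ which fixes each element of $W_0$ fixes each element of $W$.
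\end{lemma}

\begin{proof}
A \emph{turn} is an ordered pair of edges issuing from the same vertex. Since $F_n$ acts freely on oriented edges, an element of $\Delta^0$ fixes the orbit of a path if and only if it fixes the orbits of all turns of the path. It therefore suffices to prove the statement for a set of orbits of turns at translates of one vertex $v$.

Let $P=\Stab(v)$, and let $e_0,\dots,e_m$ represent the $P$-orbits of edges issuing from $v$. Each orbit of turns at $v$ has a unique representative $(e_j,ae_l)$ with $a\in P$. After composing $(\Phi,\varphi)\in\Delta^0$ with an element of $F_n$, we may assume that $\varphi(e_0)=e_0$. Then $\Phi(P)=P$ and $\varphi(e_j)=a_je_j$ with $a_j\in P$. The orbit of $(e_j,ae_l)$ is fixed if and only if
\[a_j^{-1}\Phi(a)a_l=a.\]

Embed $P$ in $\mathrm{SL}_2(\Z)$. These conditions become polynomial equations in finitely many unknowns, namely the entries of the $a_j$ and of the images under $\Phi$ of a basis of $P$. By Hilbert's basis theorem, finitely many of the equations imply the others.
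\end{proof}

For $d\in\mathcal M$, call an embedded edge path $(x_0,\dots,x_k)$ with $k\geq 1$ \emph{irreducible} if
\[d(x_0,x_k)<d(x_0,x_j)+d(x_j,x_k)\quad\text{for }0<j<k.\]
Let $W_k(d)$ be the set of orbits of irreducible paths with $k$ edges. Label each of them by the number $d(x_0,x_k)$.

\begin{lemma}\label{irreducible}
Each set $W_k(d)$ is finite, and the labelled sets $W_k(d)$, $k\geq 1$, determine $d$.
\end{lemma}

\begin{proof}
Suppose that there is an infinite sequence of irreducible paths with $k$ edges in distinct orbits. Pass to a subsequence for which the orbit of the $j$-th edge is constant for every $j$. We may also assume that for every $j$, the orbits of the turns at $x_j$ are either all equal or pairwise distinct. The second case occurs at least once.

Cut the paths into blocks at the vertices where the second case occurs. Each block then stays in a fixed orbit. Its endpoints are distinct, so they span a nondegenerate segment of $\overline T$.

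Consider one of the cutting vertices. Translate the paths so that the block ending there is a fixed path $\beta$, with terminal vertex $x$. The next block has the form $a_i\beta'$, where $\beta'$ is fixed and the $a_i\in\Stab(x)$ are pairwise distinct. Since arc stabilizers are trivial, $\Stab(x)$ acts freely on the directions at $x$. Hence the segments spanned by $\beta$ and $a_i\beta'$ overlap for at most one $i$.

So for all but finitely many paths, the segments spanned by the blocks concatenate to a geodesic of $\overline T$. This geodesic contains the cutting vertices, which contradicts irreducibility.

For the second statement, we claim that $d(x,y)$ is the minimum of the sums of labels over all concatenations of irreducible paths from $x$ to $y$. No such sum is smaller than $d(x,y)$, by the triangle inequality. To attain $d(x,y)$, start with an embedded path from $x$ to $y$. If it is not irreducible, cut it at an interior vertex where the distance is additive, and proceed by induction.
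\end{proof}

\begin{proposition}\label{smooth}
There is a Borel complete invariant for the action of $\Delta$ on $\mathcal M$.
\end{proposition}

\begin{proof}
Let $X_k$ be the disjoint union of the spaces $\mathbb R^W$, where $W$ ranges over the finite sets of orbits of paths with $k$ edges. The group $\Delta$ acts by homeomorphisms on the Polish space $X=\prod_kX_k$. By Lemma \ref{irreducible}, the labelled sets $W_k(d)$ define an injective equivariant Borel map $w:\mathcal M\to X$.

We claim that the orbit of $w(d)$ is closed. The set $W_1(d)$ consists of all orbits of oriented edges. By Lemma \ref{noether}, there is thus a number $k_0$ such that the pointwise stabilizer $N<\Delta$ of the finite set $W=\bigcup_{k\leq k_0}W_k(d)$ fixes every element of every $W_k(d)$. In particular $N$ fixes $w(d)$.

Suppose that $g_jw(d)$ converges in $X$. Then the finite set $g_jW$ is eventually constant. Along a subsequence, the restriction of $g_j$ to $W$ is constant too. The $g_j$ then lie in a single coset $gN$, and the limit is $gw(d)$. This proves the claim.

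Closed orbits are equal if and only if they meet the same members of a countable basis of $X$. The set of members met by the orbit of $w(d)$ is the required invariant.
\end{proof}

\section{The boundary of Outer space and the Gromov boundaries}\label{proofs}

It remains to assemble the results of Sections \ref{returns} and \ref{frames}.

\begin{proof}[Proof of Theorem \ref{serret}]
Consider the abstract $F_n$-graphs which occur as frames, up to isomorphisms which are equivariant for some automorphism of $F_n$. Choose one graph in each of the countably many classes.

Given $T\in\D$ and $\epsilon\leq\epsilon_0(T)$, identify $\G_\epsilon(T)$ with the chosen graph $\G$ in its class. Such an identification is specified by an automorphism of $F_n$ and the images of finitely many vertices. By Lemma \ref{measurable}, we can therefore select one in a Borel way. Pull back the metric $\epsilon^{-1}d_T$ to $\G$. Let $I(T,\epsilon)$ consist of $\G$ and the invariant of this metric from Proposition \ref{smooth}. It does not depend on the identification. Put
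\[I_k(T)=I(T,\delta_k(T)),\]
with $\delta_k(T)$ as in Corollary \ref{scales}.

Suppose that $I_k(T)=I_l(T')$ for a single pair $k,l$. By \eqref{length}, the trees $\delta_k(T)^{-1}T$ and $\delta_l(T')^{-1}T'$ lie in the same orbit. This gives the ``if'' parts of (1) and (2).

Conversely, suppose that there is a $\Phi$-equivariant homothety $T\to T'$ with ratio $\lambda$, for some $\Phi\in\Aut(F_n)$. Let $B$ be our fixed basis. For small $\epsilon$, the homothety carries the return graph of $T$ for the basis $\Phi^{-1}(B)$ at scale $\epsilon$ to $\G_{\lambda\epsilon}(T')$. By Proposition \ref{germ},
\[I(T,\epsilon)=I(T',\lambda\epsilon)\quad\text{for all small }\epsilon.\]
By Corollary \ref{scales}, the sets $\lambda D(T)$ and $D(T')$ differ by a finite set. So there is an integer $c$ such that for all large $k$,
\begin{equation}\label{shift}
\delta_{k+c}(T')=\lambda\delta_k(T)\quad\text{and}\quad I_{k+c}(T')=I_k(T).
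\end{equation}
This gives the ``only if'' part of (1), and for $\lambda=1$ that of (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{outer}]
By Theorem \ref{serret} and Proposition \ref{borel}(1), the action on $\D$ is hyperfinite. So is the action on its projectivization, as we see by choosing a Borel section.

By a theorem of Levitt \cite{Le94}, every $T\in\cv$ is a graph of actions in which trees with dense orbits, possibly points, are joined by arcs. The \emph{edges} of $T$, that is, its maximal open arcs without branch points, fall into finitely many orbits. Collapsing them gives a tree $T_d$ which belongs to $\D$ or is a point. Collapsing the components of their complement gives a tree $T_s$ which is very small and simplicial, or a point. We have $T=T_d+T_s$.

This is the only way to write $T$ as a sum $T_1+T_2$ with $T_1$ having dense orbits and $T_2$ simplicial. Indeed, alignment preserving maps preserve centers of tripods, and branch points are dense in every segment of $T_1$. So each edge of $T$ is collapsed in $T_1$, and the preimage of an open edge of $T_2$ contains no branch point of $T$.

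Thus addition of length functions is a continuous bijection from a Borel set of pairs onto $\cv$. Its inverse $T\mapsto(T_d,T_s)$ is Borel, injective and equivariant.

The simplicial trees form a countable union of open cones, and the stabilizer of a cone acts on it by permuting finitely many coordinates. So the action on simplicial trees is smooth. Proposition \ref{borel}(2) now shows that the action on $\cv$ is hyperfinite.

Finally, a projective tree without dense orbits has a unique representative for which $T_s/F_n$ has volume one. This choice is Borel and equivariant, so the action on the remaining part of $\CV$ is hyperfinite as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boundary}]
Let $\pi:\mathcal A\to\partial X$ be as in Theorem \ref{gromov}. Let $\mathcal E\subset\mathcal A$ consist of the mixing trees which are not a sum of two non-proportional trees in $\cv$.

The set $\mathcal E$ is invariant and Borel. Indeed, the trees which are such a sum form a $\sigma$-compact set. Mixing can be tested on the countably many segments whose endpoints are centers of triples in the orbit of $p_T$.

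We claim that $\mathcal E$ meets each fibre of $\pi$ in a finite nonempty set. Let $[T]$ be a mixing tree in the fibre. A nonzero invariant length measure on $T$ is positive on every nondegenerate segment, by mixing. So by Theorem \ref{gromov}, the mixing trees in the fibre correspond to the nonzero invariant non-atomic length measures on $T$. Under this correspondence, decompositions of a tree as a sum correspond to decompositions of the measure. Hence the points of $\mathcal E$ in the fibre correspond to the extreme rays of the cone in Theorem \ref{measures}, which proves the claim.

Choose a Borel section $\sigma:\partial X\to\mathcal E$ of $\pi$. Declare $\xi,\eta\in\partial X$ to be $E'$-equivalent if $\sigma(\xi)$ and $\sigma(\eta)$ lie in the same orbit. The relation $E'$ is contained in the orbit relation on $\partial X$. It is hyperfinite by Theorem \ref{outer} and Proposition \ref{borel}(2).

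For every $g\in\Out(F_n)$, the point $g^{-1}\sigma(g\xi)$ lies in the finite set $\mathcal E\cap\pi^{-1}(\xi)$. So the orbit of $\xi$ consists of finitely many $E'$-classes, and Proposition \ref{borel}(3) applies.
\end{proof}

The actions on $\FF$ and $\FZ$ are cobounded and have independent loxodromic elements. Hence every orbit in the perfect Polish space $\partial X$ is dense and meager. This shows that the relations in Theorem \ref{boundary} are not smooth, as stated in the introduction.

\section{Examples}\label{examples}

\subsection{Periodic expansions}

By Lagrange's theorem, the eventually periodic continued fractions are those of the fixed points of hyperbolic elements of $\mathrm{GL}_2(\Z)$. The sequence $I_k$ behaves in the same way.

\begin{proposition}
For $T\in\D$, the sequence $(I_k(T))$ is eventually periodic if and only if some element of $\Out(F_n)$ maps $T$ to $\lambda T$ with $\lambda\neq 1$.
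\end{proposition}

\begin{proof}
Given such an element, apply \eqref{shift} with $T'=T$. Since $\lambda\neq 1$, we have $c\neq 0$, and the sequence is eventually periodic. Conversely, if $I_k(T)=I_l(T)$ with $k\neq l$, then $\delta_k(T)^{-1}T$ and $\delta_l(T)^{-1}T$ lie in the same orbit, and $\delta_k(T)\neq\delta_l(T)$.
\end{proof}

For instance, the attracting tree of a fully irreducible automorphism has an eventually periodic sequence of return graphs, up to the action of $\Out(F_n)$.

\subsection{Measured laminations on surfaces}

Let $S$ be a compact oriented surface with nonempty boundary and free fundamental group of rank $n\geq 2$. A measured lamination on $S$ has a dual tree in $\cv$. This defines an injective Borel map which is equivariant for the natural homomorphism from the mapping class group to $\Out(F_n)$.

By Theorem \ref{outer} and Proposition \ref{borel}(2), the mapping class group of $S$ acts hyperfinitely on the space of measured laminations and on its projectivization. No minimality or filling assumption on the laminations is needed; compare \cite{PS21}.

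\end{document}
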